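\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\ez}{\mathbf e_z}

\begin{document}

\title[Interacting vortex rings]{Global dynamics and stability of interacting vortex rings for the 3D incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe for all time the motion of any finite number of thin coaxial vortex rings of the same sign with distinct speeds. The cores have size $\ep$ and arbitrary bounded vorticity distributions, and each is assumed to have nearly maximal energy. Rings of different radii may pass through one another. We prove that every core stays within $O(\ep|\log\ep|^{1/2})$ of a circular core in $L^1$, and that the centers obey Dyson's equations up to an error $O(\ep^2|\log\ep|)$, uniformly for $t\ge0$. This gives a global-in-time form of the vortex filament conjecture for several coaxial circles. It also shows that trains of thin steady rings are stable, and that two rings recover their radii, shapes and speeds after one has overtaken the other.
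\end{abstract}

\maketitle

{\small{\bf Keywords:} The 3D Euler equation; Interacting vortex rings; Nonlinear stability; Vortex filament conjecture; Monotonicity formula.}

\section{Introduction and main results}

The velocity $\mathbf v$ and the pressure $\mathsf p$ of an ideal fluid in $\mathbb R^3$ satisfy
\begin{equation*}
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla \mathsf p,\qquad \nabla\cdot\mathbf v=0 .
\end{equation*}
We consider axi-symmetric flows without swirl, with vorticity $r\xi\,\mathbf e_\theta$. Write $x=(r,z)$ for points of $\Pi=\{r>0\}$, and let $d\nu=r\,dr\,dz$ and $\nabla^\perp=(-\partial_z,\partial_r)$. The equations become
\begin{equation}\label{euler}
\partial_t\xi+u\cdot\nabla\xi=0,\qquad u=\frac1r\nabla^\perp\psi,\qquad \psi(x)=\int_\Pi G(x,x')\xi(x')\,d\nu(x'),
\end{equation}
where
\[
G(x,x')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad F(s)=\int_0^\pi\frac{\cos\alpha\,d\alpha}{\sqrt{2-2\cos\alpha+s}} .
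\]
Suppose that initially $\xi\ge0$, $(1+r)\xi\in L^\infty$ and $(1+r^2)\xi\in L^1(\nu)$. Then \eqref{euler} has a unique global solution, see \cite{Dan} and \cite[Lemma 3.4]{Choi}. The velocity is bounded, continuous and log-Lipschitz in space, and $\xi$ is transported by its flow, which preserves $\nu$. The energy and the impulse
\[
E(\xi)=\frac12\int\psi\xi\,d\nu,\qquad P(\xi)=\frac12\int r^2\xi\,d\nu
\]
are conserved.

\subsection{Interacting vortex rings}
Helmholtz \cite{Hel} already described how one vortex ring catches up with another and passes through it. Dyson \cite{Dys} formally derived ordinary differential equations for several thin coaxial rings, see also Hicks \cite{Hic}. Let the circulations be of order one and the cores of size $\ep$, and put
\[
L=|\log\ep| .
\]
To leading order, a ring of circulation $\kappa$ and radius $r$ translates with speed $\kappa L/(4\pi r)$. This is the binormal flow of a circle, and its justification is a case of the vortex filament conjecture \cite{JS}.

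On time intervals of length $O(1/L)$ this law was proved by Benedetto, Caglioti and Marchioro \cite{BCM0} for one ring, and by Butt\`a, Cavallaro and Marchioro \cite{BCM} for several rings of distinct radii. Leapfrogging of nearby rings was obtained on still shorter intervals in \cite{DDMW,DHLM}. Some special solutions with several rings are known for all time, namely the traveling clusters of \cite{ALW} and the time-periodic leapfrogging rings of \cite{GHH}.

\subsection{Stability for all time}
All-time results for general classes of data rest on the variational principle of Kelvin, Arnold and Benjamin. Choi \cite{Choi} proved the orbital stability of Hill's vortex. Cao, Lai, Qin, Zhan and Zou \cite{CLQZZ}, whose paper is our starting point, proved the uniqueness and orbital stability of a family of thin rings. Guo, Jeong and Zhao \cite{GJZ} recently showed that a single thin ring, for a broad class of data, stays concentrated and moves at the predicted speed forever.

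A system of rings with different speeds does not maximize the energy under the conserved constraints. The conservation laws alone allow its members to exchange impulse and vorticity, and to pay for this by damaging their cores. Sim \cite{Sim} treated two receding Hill's vortices under a mirror symmetry. In the plane, Abe, Jeong and Yao \cite{AJY} proved the stability of well separated Lamb dipoles ordered by their speeds, see also \cite{ACJQ}. In these results the vortices start far apart and never meet. To our knowledge, no all-time result was available for an open set of data in which vortex rings pass through one another.

\subsection{Main results and ideas of proof}
Let $\zeta\ge0$ be bounded and compactly supported, with circulation $\kappa=\int\zeta\,d\nu$. Its \emph{profile} is the radial nonincreasing function $w$ on $\mathbb R^2$ with
\[
|\{w>\lambda\}|=\ep^{-2}\nu(\{\ep^2\zeta>\lambda\})\qquad\text{for all }\lambda>0 .
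\]
The profile is preserved by transport. Set $I(\rho)=\iint\log\frac1{|y-y'|}\,\rho(y)\rho(y')\,dy\,dy'$ and
\begin{equation}\label{eV}
\begin{split}
e(R)&=\frac R{4\pi}\Big[\kappa^2\Big(\log\frac{8R^{3/2}}\ep-2\Big)+I(w)\Big],\\
V(R)&=\frac{e'(R)}{\kappa R}=\frac\kappa{4\pi R}\Big[\log\frac{8R^{3/2}}\ep-\frac12+\frac{I(w)}{\kappa^2}\Big].
\end{split}
\end{equation}
These are the classical energy and the Kelvin--Hicks speed of the ring with circular core
\[
\Xi[X](x)=\ep^{-2}w\big(\sqrt R\,(x-X)/\ep\big),\qquad X=(R,Z).
\]

Fix $N\ge2$ and $M\ge1$. We consider data $\xi^0=\xi^0_1+\dots+\xi^0_N+\xi^0_*$, with all terms nonnegative. Let $\kappa_j,w_j,e_j,V_j,\Xi_j$ be the objects attached to $\xi_j^0$, and put
\[
r_j=\big(2P(\xi_j^0)/\kappa_j\big)^{1/2},\qquad v_j=\frac{\kappa_j}{4\pi r_j}.
\]
Our assumptions are the following.
\begin{itemize}
\item[(H1)] $\xi^0\le M\ep^{-2}$, $r\xi^0\in L^\infty$, and $\int(1+r^2)\xi_*^0\,d\nu\le M\ep^2$.
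\item[(H2)] $\kappa_j,r_j\in[1/M,M]$, the support of $\xi_j^0$ lies in $B(x_j,M\ep)$ with $x_j=(r_j,z_j)$ for some $z_j\in\mathbb R$, and
\[
E(\xi_j^0)\ge e_j(r_j)-M\ep^2L .
\]
\item[(H3)] For $i<j$ one has $v_i-v_j\ge1/M$, and either $|r_i-r_j|\ge1/M$ or $z_i-z_j\ge1/M$.
\end{itemize}
Condition (H3) says that the limiting circles have different speeds and never collide. No upper bound on their initial distances is required. Let $\xi_j(t)$ denote $\xi_j^0$ transported by the flow of the solution $\xi(t)$.

\begin{theorem}\label{main}
There are $\ep_0,C>0$, depending only on $N$ and $M$, with the following property. If $0<\ep<\ep_0$ and {\rm(H1)--(H3)} hold, then there are $C^1$ curves $X_j=(R_j,Z_j)$ with $|X_j(0)-x_j|\le C\ep$ such that the following hold for all $t\ge0$ and all $j$.
\begin{itemize}
\item[(i)] Each core keeps its shape:
\[
\int\big|\xi_j(t)-\Xi_j[X_j(t)]\big|\,d\nu\le C\ep L^{1/2},\qquad
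\int_{|x-X_j(t)|>C\ep}(1+r^2)\xi_j(t)\,d\nu\le C\ep^2L .
\]
\item[(ii)] The centers obey Dyson's equations:
\[
\Big|\dot X_j-V_j(R_j)\ez-\frac1{R_j}\sum_{i\ne j}\kappa_i\nabla_x^\perp G(X_j,X_i)\Big|\le C\ep^2L .
\]
\item[(iii)] The circles follow the binormal flow: $|R_j-r_j|\le C/L$ and $|\dot Z_j-v_jL|\le C$.
\end{itemize}
\end{theorem}

In two situations each ring is close to an axial translate of its initial state. The first is a train of rings. The second includes the passage of one ring through another.

\begin{corollary}\label{cor}
In Theorem \ref{main}, suppose that either
\begin{itemize}
\item[(a)] $z_j-z_{j+1}\ge\ep^{-1}$ for all $j<N$, and $t\ge0$ is arbitrary; or
\item[(b)] $N=2$, $|z_1-z_2|\ge\ep^{-1}$ and $|Z_1(t)-Z_2(t)|\ge\ep^{-1}$.
\end{itemize}
Then $|R_j(t)-r_j|\le C\ep^2$, $|\dot Z_j(t)-V_j(r_j)|\le C\ep^2L$, and
\[
\int\big|\xi_j(t)-\xi_j^0\big(\cdot-(Z_j(t)-Z_j(0))\ez\big)\big|\,d\nu\le C\ep L^{1/2}.
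\]
\end{corollary}

\begin{remark}\label{examples}
The energy condition in (H2) holds for every circular core $\Xi[X]$, with any bounded, compactly supported, nonincreasing profile. It also holds for every thin steady ring that maximizes the energy among its rearrangements of the same impulse. This includes the rings of \cite{FT} and the stable rings of \cite{CLQZZ}. Moreover, the assumptions persist, with a larger $M$, under perturbations of size $\ep^2$ in $L^1((1+r^2)d\nu)$ that respect the sign and the pointwise bounds in (H1). These claims are checked at the end of Section \ref{sec3}.
\end{remark}

\begin{remark}
We do not treat rings of opposite signs, or of equal speeds as in leapfrogging. The energy condition in (H2) is not needed in \cite{BCM,GJZ}. Here it ensures that the vorticity shed by a ring is too weak to catch up with any ring.
\end{remark}

The proof follows the defect between $e_j$ and the actual energy of the $j$th ring. This defect controls the shape of the core, by the quantitative Riesz inequality of Yan and Yao \cite{YY}. That inequality was used for planar vortices by Meyer \cite{Mey}. The other rings change both the energy and the impulse of a core. The two changes cancel in the defect if the speed of the core equals $V_j$ to \emph{second} order in its deformation. This is false for the usual centroid, but true for the centroid weighted by $\sqrt r$. Finally, shed vorticity is slow, so it can only travel from a ring to those behind it. This yields a monotonicity formula, in the spirit of Martel, Merle and Tsai \cite{MMT} for solitons and of \cite{AJY}.

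Section \ref{sec2} contains the localized conservation laws. Section \ref{sec3} studies the energy of one core. The main results are proved in Section \ref{sec4}. Constants $c,C>0$, and those in $O(\cdot)$, depend only on $N$ and $M$, and $\ep$ is always small in terms of $N$ and $M$. We write $d\mu=\xi\,d\nu$ and $d=|x-x'|$.

\section{Localized conservation laws}\label{sec2}

\subsection{The Green function}
We use the classical expansions of the elliptic integral $F$, see for example \cite{FS}. One has $F>0$ and $|F^{(k)}(s)|\le C_ks^{-k-3/2}$. Near $s=0$,
\[
F(s)=F_1(s)\log\tfrac1s+F_2(s),\qquad F_1(0)=\tfrac12,\quad F_2(0)=\log8-2,
\]
with $F_1,F_2$ analytic. Hence near the diagonal $G=A_1\log\frac1d+A_2$, where $A_1,A_2$ are smooth and symmetric, and
\begin{equation}\label{diag}
A_1=\frac{\sqrt{rr'}}{2\pi}+O(d^2),\qquad A_2=\frac{\sqrt{rr'}}{2\pi}\big(\log(8\sqrt{rr'})-2\big)+O(d^2)
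\end{equation}
locally uniformly in $r$. On all of $\Pi\times\Pi$,
\begin{equation}\label{Gb}
G\le C\frac{rr'}d,\qquad |\nabla_xG|\le C\frac rd\min\Big\{1,\frac{r'}d\Big\}^2 .
\end{equation}
Indeed $F\le Cs^{-1/2}$, and $|\nabla_xG|\le C\sqrt{rr'}\,[(F+s|F'|)/r+s|F'|/d]$ with $s=d^2/(rr')$. If $s\le1$, then $r$ and $r'$ are comparable and $d\le Cr$. If $s\ge1$, then $r+r'\le Cd$. Both cases give \eqref{Gb}.

If $r$ stays in a compact subset of $(0,\infty)$ and $d$ is bounded below, then
\begin{equation}\label{far}
|\nabla_x^kG|\le C_k\,r'^2d^{-3}.
\end{equation}
If $r'$ also stays in a compact subset, all derivatives of $G$ in $(x,x')$ are $O(d^{-3})$.

\begin{lemma}\label{weak}
If $0\le\xi\le\Lambda$ and $\int(1+r^2)\,d\mu\le\sigma\le\Lambda$, then $|u|+(1+r^2)^{-1}\psi\le C\sqrt{\Lambda\sigma}$.
\end{lemma}

\begin{proof}
Let $H=|\nabla_xG|/r+G/(1+r^2)$ and $\lambda=\sqrt{\sigma/\Lambda}/(1+r)\le1$. For $d\le\lambda$ we have $H\le C/d$, so this region contributes at most $C\Lambda(1+r)\lambda$. For $d>\lambda$, \eqref{Gb} gives $H\le C(1+r'^2)/((1+r)\lambda)$. To see this, note that either $r\le2(1+r')$ or $d\ge r/2\ge1$. Both contributions are at most $C\sqrt{\Lambda\sigma}$.
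\end{proof}

\subsection{Circulation, impulse and energy}
Let $\theta(x,t)$ be a $C^1$ function, bounded together with its first derivatives and $\nabla^2\theta$. Write $D_t=\partial_t+u\cdot\nabla$ and
\[
\Gamma_\theta=\int\theta\,d\mu,\qquad P_\theta=\frac12\int\theta r^2\,d\mu,\qquad E_\theta=\frac12\int\theta\psi\,d\mu .
\]

\begin{lemma}\label{laws}
These functions are locally Lipschitz in time, $\dot\Gamma_\theta=\int D_t\theta\,d\mu$, and
\begin{align}
\dot P_\theta&=\frac12\int r^2D_t\theta\,d\mu+\frac12\iint\big(\theta(x')-\theta(x)\big)\,\partial_zG(x,x')\,d\mu\,d\mu,\label{Pdot}\\
\dot E_\theta&=\frac12\int\psi D_t\theta\,d\mu+\frac12\iint\big(\theta(x')-\theta(x)\big)\,u(x)\cdot\nabla_xG(x,x')\,d\mu\,d\mu .\label{Edot}
\end{align}
Moreover, for every $x\in\Pi$,
\begin{equation}\label{comm}
\int|\theta(x')-\theta(x)|\,|\nabla_xG(x,x')|\,d\mu(x')\le Cr\big(|\nabla\theta(x)|+\|\nabla^2\theta\|_\infty\big).
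\end{equation}
\end{lemma}

\begin{proof}
Differentiate along particle paths, which is justified by \eqref{Gb} and the boundedness of $u$. For \eqref{Pdot}, use $u\cdot\nabla(r^2/2)=-\partial_z\psi$ and the antisymmetry of $\partial_zG$. In $E_\theta=\frac12\iint\theta(x)G\,d\mu\,d\mu$, the derivative of $G$ gives
\[
\frac12\iint\big(\theta(x')+\theta(x)\big)\,u(x)\cdot\nabla_xG\,d\mu\,d\mu .
\]
The term with $\theta(x)$ vanishes because $u\cdot\nabla\psi=0$, so we may change its sign. This is \eqref{Edot}.

For \eqref{comm}, use $|\theta(x')-\theta(x)|\le|\nabla\theta(x)|d+\|\nabla^2\theta\|_\infty d^2$. By \eqref{Gb} we have $d|\nabla_xG|\le Cr$ and $d^2|\nabla_xG|\le Crr'$, and $\int(1+r^2)\,d\mu\le C$ by conservation.
\end{proof}

\section{The energy of a single core}\label{sec3}

Here time is fixed and we drop the index $j$. Thus $0\le\xi\le M\ep^{-2}$, and $\zeta\ge0$ is a function whose profile $w$ and circulation $\kappa$ are those of one of the $\xi_j^0$. Put $K_0=6M^2$. By (H2), $w$ is supported in $\{|y|<K_0\}$.

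\subsection{A planar estimate}
We use the following case of the theorem of Yan and Yao \cite{YY}. Let $\rho\ge0$ be bounded and compactly supported in $\mathbb R^2$, with symmetric decreasing rearrangement $\rho^*$. Then
\begin{equation}\label{YY}
I(\rho^*)-I(\rho)\ge c\inf_{a\in\mathbb R^2}\|\rho-\rho^*(\cdot-a)\|_1^2,
\end{equation}
where $c>0$ depends only on a lower bound for $\|\rho\|_1$ and on upper bounds for $\|\rho\|_\infty$ and for the radius of the support.

\begin{lemma}\label{planar}
There is $K\ge3K_0$, depending only on $M$, with the following property. Let $0\le\rho\le M$ have compact support, with $\int_{|y|<K_0}\rho\ge\kappa/2$. Suppose that $\|\rho-\tilde\rho\|_1\le b\le\kappa/4$ for some rearrangement $\tilde\rho$ of $w$. Put
\[
\Delta_0=\inf_a\|\rho-w(\cdot-a)\|_1,\qquad T=\int_{|y|>K}\rho\log|y|\,dy .
\]
Then
\[
I(w)-I(\rho)\ge c\big(\Delta_0^2+T+|I(w)-I(\rho)|\big)-Cb .
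\]
\end{lemma}

\begin{proof}
In this proof, constants depend on $K$ only when indicated. Let $\rho_1,\tilde\rho_1$ be the restrictions of $\rho,\tilde\rho$ to $\{|y|\le K\}$, and let $m_o=\int(\rho-\rho_1)\le T/\log K$. For $|y|>K$, the logarithmic potential of $\rho+\rho_1$ is at most $C-\kappa\log|y|$. Therefore
\[
I(\rho)\le I(\rho_1)-\kappa T+Cm_o\le I(\tilde\rho_1)-\kappa T+Cm_o+C_Kb .
\]
We have $\tilde\rho_1^*\le w$, and both $\|w-\tilde\rho_1^*\|_1$ and $\|\rho-\tilde\rho_1\|_1$ are at most $m_o+b$. In particular $I(\tilde\rho_1^*)\le I(w)+C(m_o+b)$. Fix $K$ so large that the terms $Cm_o$ add up to at most $\kappa T/2$. Applying \eqref{YY} to $\tilde\rho_1$, we get
\[
I(w)-I(\rho)\ge c_K(\Delta_0^2+T)-C_Kb .
\]
This implies $I(w)-I(\rho)\ge|I(w)-I(\rho)|-2C_Kb$. The mean of the last two inequalities is the claim.
\end{proof}

\subsection{Centers and moments}
Let $0<\ell\le1/(16M)$. It will be fixed in Proposition \ref{core}. Until then constants are independent of $\ell$, and $\ep$ is small also in terms of $\ell$. Choose $\varphi\in C_c^\infty(B(0,\ell))$ with $0\le\varphi\le1$ and $\varphi=1$ on $B(0,\ell/2)$. We call $X=(R,Z)$ a \emph{center} if $1/(2M)\le R\le2M$ and
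\begin{equation}\label{center}
\int\varphi(x-X)(r^2-R^2)\,d\mu=\int\varphi(x-X)\sqrt r\,(z-Z)\,d\mu=0 .
\end{equation}
Let $B=B(X,\ell)$ and $m=\mu(B)$, and introduce the coordinates
\[
p=\Big(\frac{r^2-R^2}{2R},\,z-Z\Big),\qquad y=\frac{\sqrt R}\ep\,p .
\]
Then $d\nu=\ep^2dy$, so $\ep^2\zeta$, as a function of $y$, is a rearrangement of $w$. Define $\rho(y)=\ep^2(\xi1_B)(x)$, let $T$ be as in Lemma \ref{planar}, and set
\[
\Delta=\|\rho-w\|_1,\qquad Q=\Delta^2+T+|I(w)-I(\rho)|,\qquad b=\int|\xi1_B-\zeta|\,d\nu .
\]
Note that $|m-\kappa|\le b$. In Lemma \ref{moments} and Proposition \ref{core} we assume that
\begin{equation}\label{standing}
X\text{ is a center},\qquad\int_{|y|<K_0}\rho\ge\frac\kappa2,\qquad b\le\ep,\qquad T\le\ep^2L^2 .
\end{equation}

\begin{lemma}\label{moments}
One has
\begin{equation}\label{mom}
\mu\big(B\setminus B(X,\tfrac\ell4)\big)\le\frac{CT}L,\qquad
\Big|\int_Bp\,d\mu\Big|+\int_B|p|^2\,d\mu\le C\Big(\ep^2+\frac{\ell T}L\Big).
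\end{equation}
Let $k=a_1(x,x')\log\frac1d+a_2(x,x',n)$, where $n=(x-x')/d$. Assume that $a_1,a_2$ are bounded in $C^2$, that $a_2$ is even in $n$, and that $a_2(X,X,n)=\bar a_2$ does not depend on $n$. Then
\begin{equation}\label{double}
\iint_{B\times B}k\,d\mu\,d\mu=a_1(X,X)\Big(m^2\log\frac{\sqrt R}\ep+I(\rho)\Big)+\bar a_2m^2+O(\ep^2L+\ep\Delta+\ell T).
\end{equation}
\end{lemma}

\begin{proof}
On $B\setminus B(X,\ell/4)$ we have $\log|y|\ge L/2$, which gives the first bound. On $B$ we have $|y|\le C\ell/\ep$. Since $t/\log t$ increases for $t\ge3$,
\begin{equation}\label{tail}
\ep|y|\le C\ell L^{-1}\log|y|\qquad\text{on }B\cap\{|y|>K\}.
\end{equation}
This bounds the second moment. The bound on the first moment follows from these two bounds and \eqref{center}, because $\sqrt{r/R}=1+O(|p|)$.

We have $p-p'=S(x-x')$ with $S=\mathrm{diag}(\frac{r+r'}{2R},1)$, and $S$ is the identity at $(X,X)$. So $k$ has the same form in the variables $p,p'$, with the same values at the center. Expand its coefficients at $p=p'=0$. The terms of order zero give the main term in \eqref{double}. Since $\sup_p\int_B|\log|p-p'||\,d\mu(p')\le CL$, the quadratic remainders are $O(\ep^2L+\ell T)$ by \eqref{mom}. The same holds for the linear terms that carry the factor $\log(\sqrt R/\ep)$.

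After exchanging $y$ and $y'$ if necessary, the other linear terms have the form
\[
\ep\iint y_i\,J(y-y')\rho(y)\rho(y')\,dy\,dy',
\]
where $J$ is even and $|J(y)|\le C(1+|\log|y||)$. Such a term vanishes when $\rho=w$, by the symmetry $(y,y')\mapsto(-y,-y')$. Since $T\le1$, we have $|J|*(\rho+w)\le C\log(2+|y|)$. Hence the term is bounded by
\[
C\ep\int(1+|y|)\log(2+|y|)\,|\rho-w|\,dy\le C(\ep\Delta+\ell T).\qedhere
\]
\end{proof}

\subsection{Coercivity}
Define the energy defect of the core by
\[
\mathcal D=e(R)+V(R)\Big(P(\xi1_B)-\frac{\kappa R^2}2\Big)+\frac{3\kappa RL}{8\pi}(m-\kappa)-E(\xi1_B).
\]

\begin{proposition}\label{core}
There is $\ell$, depending only on $M$, such that \eqref{standing} implies
\[
cQ-C(\ep^2L+b)\le\mathcal D\le C(Q+\ep^2L+b).
\]
\end{proposition}

\begin{proof}
By \eqref{diag} and \eqref{double},
\begin{equation}\label{Eexp}
E(\xi1_B)=\frac R{4\pi}\Big[m^2\Big(\log\frac{8R^{3/2}}\ep-2\Big)+I(\rho)\Big]+O(\ep^2L+\ep\Delta+\ell T).
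\end{equation}
Also $P(\xi1_B)=mR^2/2+R\int_Bp_1\,d\mu$ and $V(R)=\kappa L/(4\pi R)+O(1)$. The multiples of $L(m-\kappa)$ in $\mathcal D$ cancel, since $\frac18+\frac38=\frac12$. With \eqref{mom} we obtain
\begin{equation}\label{Dexp}
\mathcal D=\frac R{4\pi}\big(I(w)-I(\rho)\big)+O(b+\ep^2L+\ep\Delta+\ell T).
\end{equation}
This gives the upper bound.

We claim that $\Delta\le C(\Delta_0+\ep+T^{1/2})$. Let $\Delta_a=\|\rho-w(\cdot-a)\|_1$. If $|a|>2K_0$, then $\Delta_a\ge\kappa/2\ge c\Delta$. If $|a|\le2K_0$, then \eqref{mom} and \eqref{tail} give
\[
\kappa|a|\le\Big|\int y\rho\,dy\Big|+K\Delta_a+\int_{|y|>K}|y|\rho\,dy\le C\Big(\Delta_a+\ep+\frac T{\ep L}\Big),
\]
and $T/(\ep L)\le T^{1/2}$ by \eqref{standing}. The superlevel sets of $w$ are discs, so $\|w-w(\cdot-a)\|_1\le C|a|$. The claim follows.

Lemma \ref{planar} now gives $I(w)-I(\rho)\ge cQ-C(b+\ep^2)$. Insert this in \eqref{Dexp}. We absorb $\ep\Delta$ by Young's inequality, and $\ell T$ by fixing $\ell$ small.
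\end{proof}

\begin{proof}[Proof of the claims in Remark \ref{examples}]
Use the coordinates $y$ centered at $x_j$. The function $\ep^{-2}w_j(y)$ is a rearrangement of $\xi_j^0$ with the same impulse. By \eqref{Eexp} its energy is $e_j(r_j)+O(\ep^2L)$. So a maximizer satisfies the energy condition. The rings of \cite{CLQZZ} are such maximizers by the proof of Theorem 4.3 there.

For $\xi_j^0=\Xi[X]$ one has $r_j=R+O(\ep^2)$. Expand $rr'A_1$ and $rr'A_2$ at $(X,X)$. The linear terms cancel by symmetry, so $E(\Xi[X])=e(R)+O(\ep^2L)$.

For perturbed data, take as cores the restrictions to the balls $B(x_j,M\ep)$. Since rearrangement is a contraction in $L^1$, both $E(\xi_j^0)$ and $e_j(r_j)$ change by $O(\ep^2L)$.
\end{proof}

\section{Global dynamics and stability}\label{sec4}

Given centers $X_1,\dots,X_N$ at time $t$, let $B_j,T_j,Q_j,\mathcal D_j$ be the objects of Section \ref{sec3} for $X=X_j$ and $\zeta=\xi_j(t)$. Put $\Omega=\Pi\setminus\bigcup_jB_j$ and
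\[
\sigma=\int_\Omega(1+r^2)\,d\mu,\qquad b_*=\sum_j\int_{\Pi\setminus B_j}\xi_j\,d\nu,\qquad q=\ep^2L+\sum_jQ_j+L(\sigma+b_*).
\]
The number $b$ of each core is at most $b_*+M\ep^2\le Cq/L$.

At $t=0$, the equations \eqref{center} express $R^2$ and $Z$ as weighted means of $r^2$ and $z$. By (H1), (H2) and Brouwer's theorem they have a solution $X_j(0)$ within distance $2M\ep$ of $x_j$, and $R_j(0)=r_j+O(\ep^2)$. The support of $\xi_j^0$ lies in $\{|y|<K_0\}$. Hence $b_*=0$, $\sigma\le M\ep^2$, $T_j\le C\ep^2L$, and \eqref{standing} holds. Since $E(\xi^01_{B_j})\ge E(\xi_j^0)$, (H2) gives $\mathcal D_j\le C\ep^2L$. By Proposition \ref{core},
\begin{equation}\label{q0}
q(0)\le C\ep^2L .
\end{equation}

In Subsections \ref{sec41} and \ref{sec42} we work on an interval $[0,t_*)$ on which the centers can be continued continuously and satisfy
\begin{equation}\label{boot}
q\le\ep^2L^2,\qquad|R_j-r_j|\le L^{-1/2},\qquad|X_i-X_j|\ge\frac1{2M}\quad(i\ne j).
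\end{equation}
Then \eqref{standing} holds for every core. We write
\[
g(t)=\max\Big\{1,\min_{i\ne j}|Z_i-Z_j|\Big\},\qquad\Phi_j(x,t)=\sum_{i\ne j}\kappa_iG(x,X_i(t)),
\]
so that $|X_i-X_j|\ge cg$ for $i\ne j$.

\subsection{The law of motion}\label{sec41}
Taylor's formula and \eqref{mom} give
\begin{equation}\label{dirac}
\int_{B_j}f\,d\mu=\kappa_jf(X_j)+O\big(L^{-1}q\,\|f\|_{C^2(B_j)}\big).
\end{equation}
The integral of $(1+r^2)\,d\mu$ outside the balls $B(X_j,\ell/4)$ is at most $Cq/L\le C\ep^2L$. Apply Lemma \ref{weak} to this part of $\mu$, and \eqref{Gb} to the rest. We find
\begin{equation}\label{slow}
|u|+\frac\psi{1+r^2}\le CL^{1/2}\qquad\text{outside }\bigcup_jB(X_j,\ell/2).
\end{equation}
Thus the fluid away from the cores is much slower than the rings.

Next, for $f\in C^3(\overline{B_j})$ and $Y=\nabla f/r$,
\begin{equation}\label{sym}
\int_{B_j}u\cdot\nabla f\,d\mu=\iint_{B_j\times B_j}k_f\,d\mu\,d\mu+\kappa_j\nabla^\perp\Phi_j(X_j)\cdot Y(X_j)+O(q\|f\|_{C^3}),
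\end{equation}
where $k_f=\frac12\big(\nabla_x^\perp G\cdot Y(x)+\nabla_{x'}^\perp G\cdot Y(x')\big)$. The first term comes from the velocity generated by $B_j$. The second comes from the other balls, by \eqref{dirac}. The velocity generated by $\Omega$ is $O(\sigma)$ on $B(X_j,\ell/2)$. On the rest of $B_j$, whose mass is $O(q/L)$, it is $O(L^{1/2})$.

Write $n^\perp=(-n_2,n_1)$. The kernel $k_f$ equals $a_1\log\frac1d+a_2$, with
\begin{equation}\label{kf}
\begin{split}
a_1&=\tfrac12\big(\nabla_x^\perp A_1\cdot Y(x)+\nabla_{x'}^\perp A_1\cdot Y(x')\big),\\
a_2&=\tfrac12\big(\nabla_x^\perp A_2\cdot Y(x)+\nabla_{x'}^\perp A_2\cdot Y(x')\big)-\tfrac12A_1\,n^\perp\cdot\int_0^1DY\big(x'+\lambda(x-x')\big)n\,d\lambda .
\end{split}
\end{equation}
In particular
\begin{equation}\label{symb}
\Big|\int_{B_j}u\cdot\nabla f\,d\mu\Big|\le CL\|f\|_{C^3(B_j)} .
\end{equation}

\begin{lemma}\label{motion}
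The centers are nondegenerate solutions of \eqref{center}. They are $C^1$ in time, and
\begin{equation}\label{dyson}
\dot X_j=V_j(R_j)\ez+R_j^{-1}\nabla^\perp\Phi_j(X_j)+O(q).
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $j$ and set
\[
f=(f_1,f_2)=\varphi(x-X)\Big(\frac{r^2-R^2}{2R},\ \sqrt{\frac rR}\,(z-Z)\Big).
\]
Then \eqref{center} reads $\Psi(X,t):=\int f\,d\mu=0$. The function $\Psi$ is $C^1$. By \eqref{dirac}, $\partial_X\Psi=-\kappa\,\mathrm{Id}+O(q/L)$, so the implicit function theorem applies. Moreover $\partial_t\Psi=\int u\cdot\nabla f\,d\mu$, which we compute by \eqref{sym} and \eqref{double}.

For $f_1$, the field $Y$ equals $(1/R,0)$ near $X$. By \eqref{diag} and \eqref{kf}, both $a_1$ and $a_2$ vanish at $(X,X)$. Hence $\iint k_{f_1}\,d\mu\,d\mu=O(q)$.

For $f_2$, one has near $X$
\[
Y=\Big(\frac{z-Z}{2r^{3/2}R^{1/2}},\ \frac1{\sqrt{rR}}\Big),\qquad DY(X)n=-\frac{n^\perp}{2R^2}.
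\]
So $a_2(X,X,n)$ is independent of $n$, which is the reason for the weight $\sqrt r$. Explicitly,
\[
a_1(X,X)=\frac1{4\pi R},\qquad\bar a_2=\frac{\log(8R)-1}{4\pi R}+\frac1{8\pi R}.
\]
Now \eqref{double} and \eqref{eV} give
\[
\iint k_{f_2}\,d\mu\,d\mu=\frac1{4\pi R}\Big[m^2\Big(\log\frac{8R^{3/2}}\ep-\frac12\Big)+I(\rho)\Big]+O(q)=\kappa V(R)+O(q).
\]
Since $\dot X=-(\partial_X\Psi)^{-1}\partial_t\Psi$ and $V=O(L)$, we obtain \eqref{dyson}.
\end{proof}

By \eqref{boot} and \eqref{dyson}, $\dot X_j=v_jL\ez+O(L^{1/2})$. Hence (H3) gives
\begin{equation}\label{gint}
\dot Z_i-\dot Z_j\ge cL\quad(i<j),\qquad\int_0^{t_*}g^{-2}\,dt\le\frac CL .
\end{equation}

\subsection{The energy defect of each ring}\label{sec42}
On a subinterval of $[0,t_*)$, let $\theta_1,\dots,\theta_N\ge0$ be functions as in Lemma \ref{laws} such that
\begin{equation}\label{part}
\sum_j\theta_j=1,\qquad\|\nabla^2\theta_j\|_\infty\le Cg^{-2},\qquad\theta_j(x)=\delta_{ij}\ \text{ if }\mathrm{dist}(x,B_i)\le\ell g .
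\end{equation}
Write $\Gamma_j,P_j,E_j$ for the quantities localized by $\theta_j$, and put
\[
\hat R_j=(2P_j/\kappa_j)^{1/2},\qquad k_j=\frac{3\kappa_jr_jL}{8\pi},\qquad\sigma_j=\int_\Omega\theta_j(1+r^2)\,d\mu .
\]
By \eqref{dirac}, $\hat R_j=R_j+O(q/L)$. Let $f_{jj}=-\Phi_j$, and $f_{ji}=\kappa_jG(\cdot,X_j)$ for $i\ne j$. Define
\begin{align*}
\mathcal N_j&=\sum_i\int\varphi(x-X_i)\big(f_{ji}(x)-f_{ji}(X_i)\big)\,d\mu,\\
\mathcal H_j&=e_j(\hat R_j)+k_j(\Gamma_j-\kappa_j)-E_j+\tfrac12\kappa_j\Phi_j(X_j)+\tfrac12\mathcal N_j .
\end{align*}

\begin{proposition}\label{defect}
Under \eqref{boot} and \eqref{part},
\begin{equation}\label{Hco}
c(Q_j+L\sigma_j)-C(\ep^2L+L^{-1/2}q)\le\mathcal H_j\le Cq,
\end{equation}
and
\begin{equation}\label{Hdot}
\dot{\mathcal H}_j=\int\Big(\frac{r^2}2V_j(\hat R_j)+k_j-\frac\psi2\Big)D_t\theta_j\,d\mu+O\Big(L\int(1+r^2)|\nabla\theta_j|\,d\mu+g^{-2}q\Big).
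\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1. Coercivity.} By \eqref{slow}, $\int_\Omega\psi\,d\mu\le CL^{-1/2}q$. Together with \eqref{dirac} this gives
\begin{equation}\label{Esplit}
E_j=E(\xi1_{B_j})+\tfrac12\kappa_j\Phi_j(X_j)+O(L^{-1/2}q),\qquad\mathcal N_j=O(q/L).
\end{equation}
As a function of $P_j$, the quantity $e_j(\hat R_j)$ has derivative $V_j(\hat R_j)$ and second derivative $O(L)$. Also $k_j=3\kappa_jR_jL/(8\pi)+O(L^{1/2})$. Therefore
\[
\mathcal H_j=\mathcal D_j+\int_\Omega\theta_j\Big(\frac{r^2}2V_j(R_j)+k_j\Big)d\mu+O(L^{-1/2}q).
\]
The integral is comparable to $L\sigma_j$, so \eqref{Hco} follows from Proposition \ref{core}.

\emph{Step 2. The impulse.} Let $\mathcal R$ denote any term bounded like the error in \eqref{Hdot}. The double integral in \eqref{Pdot} has a symmetric integrand. Pairs with at least one point in $\Omega$ are therefore controlled by \eqref{comm}, integrated over $x\in\Omega$. For pairs of points in the balls we use \eqref{dirac} and \eqref{far}. This yields
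\begin{equation}\label{Pj}
\dot P_j=\frac12\int r^2D_t\theta_j\,d\mu-\kappa_j\partial_z\Phi_j(X_j)+L^{-1}\mathcal R .
\end{equation}

\emph{Step 3. The energy.} In the double integral in \eqref{Edot}, the region $x\in\Omega$ contributes $\mathcal R$, by \eqref{comm} and \eqref{slow}. The region $x\in B_i$ contributes $\frac12\int_{B_i}u\cdot\nabla\tilde f_{ji}\,d\mu$, where
\[
\tilde f_{ji}(x)=\int G(x,x')\big(\theta_j(x')-\delta_{ij}\big)\,d\mu(x').
\]
By \eqref{part}, only points with $d\ge\ell g$ enter this integral. So \eqref{far} and \eqref{dirac} give $\|\tilde f_{ji}-f_{ji}\|_{C^3(B_i)}\le Cg^{-3}q/L$. By \eqref{symb} we may replace $\tilde f_{ji}$ by $f_{ji}$, at the cost of $\mathcal R$.

Let $h=\varphi(x-X_i)(f_{ji}(x)-f_{ji}(X_i))$. Then
\[
\frac d{dt}\int h\,d\mu=\int u\cdot\nabla h\,d\mu+\int\partial_th\,d\mu .
\]
We have $\nabla h=\nabla f_{ji}$ on $B(X_i,\ell/2)$. By \eqref{mom} and \eqref{slow}, the first integral equals $\int_{B_i}u\cdot\nabla f_{ji}\,d\mu+\mathcal R$. Also $\|\partial_th\|_{C^2}\le CLg^{-3}$, and $\partial_th=-\dot X_i\cdot\nabla f_{ji}(X_i)$ at $x=X_i$. We evaluate the second integral by \eqref{dirac} and sum over $i$:
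\begin{align*}
\sum_i\int_{B_i}u\cdot\nabla f_{ji}\,d\mu&=\dot{\mathcal N}_j+\sum_i\kappa_i\dot X_i\cdot\nabla f_{ji}(X_i)+\mathcal R\\
&=\dot{\mathcal N}_j+\frac d{dt}\big(\kappa_j\Phi_j(X_j)\big)-2\kappa_j\dot X_j\cdot\nabla\Phi_j(X_j)+\mathcal R .
\end{align*}
Insert \eqref{dyson} and use $\nabla^\perp\Phi_j\cdot\nabla\Phi_j=0$. We conclude that
\begin{equation}\label{Ej}
\frac d{dt}\Big(E_j-\tfrac12\kappa_j\Phi_j(X_j)-\tfrac12\mathcal N_j\Big)=\frac12\int\psi D_t\theta_j\,d\mu-\kappa_jV_j(R_j)\partial_z\Phi_j(X_j)+\mathcal R .
\end{equation}

Finally, multiply \eqref{Pj} by $V_j(\hat R_j)=V_j(R_j)+O(q)$, add $k_j\dot\Gamma_j$, and subtract \eqref{Ej}. The terms containing $\partial_z\Phi_j$ cancel up to $\mathcal R$. This proves \eqref{Hdot}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
At $t=0$ the inequalities \eqref{boot} are strict, by \eqref{q0} and (H3). The centers are nondegenerate and $q$ is continuous in time. So there is a maximal interval $[0,t_*)$, $t_*>0$, on which \eqref{boot} holds.

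By \eqref{gint}, the set of times with $\min_{i\ne j}|Z_i-Z_j|\le1$ is a union of at most $N^2$ intervals, of total length at most $C/L$. We call them \emph{passing intervals}. The rest of $[0,t_*)$ consists of at most $N^2+1$ \emph{separated intervals}. On each interval of either type we will choose a partition satisfying \eqref{part}, and set
\[
\beta=\sum_j\int(1-\theta_j)\xi_j\,d\nu,\qquad\mathcal L=\sum_j\gamma^j\mathcal H_j+\gamma^{N+1}L\beta+C_1\ep^2L .
\]
The constant $\gamma\in(0,1)$ is fixed in Step 1. We have $\beta\le b_*\le\beta+\sigma$ and $\sum_j\sigma_j=\sigma$. So \eqref{Hco} shows that, for $C_1$ large,
\begin{equation}\label{equiv}
cq\le\mathcal L\le Cq .
\end{equation}
Let $t_0$ denote the left endpoint of the interval under consideration.

\emph{Step 1. Separated intervals.} On such an interval, renumber the rings so that $Z_1>\dots>Z_N$. Fix a smooth nondecreasing function $\eta$ with $\eta=0$ on $(-\infty,\frac13]$ and $\eta=1$ on $[\frac23,\infty)$. Put $\chi_0=0$, $\chi_N=1$, and
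\[
\chi_j=\eta\Big(\frac{z-Z_{j+1}}{Z_j-Z_{j+1}}\Big)\quad(0<j<N),\qquad\theta_j=\chi_j-\chi_{j-1}.
\]
Then \eqref{part} holds. Let $S_j=\int(1+r^2)\partial_z\chi_j\,d\mu\ge0$, so that $S_0=S_N=0$.

The support of $\partial_z\chi_j$ lies in $\Omega$. There
\[
D_t\chi_j=-(W-u\cdot\ez)\,\partial_z\chi_j,
\]
where $W$ is a convex combination of $\dot Z_j$ and $\dot Z_{j+1}$. By \eqref{dyson} and \eqref{slow}, the factor $W-u\cdot\ez$ is positive and comparable to $L$. By \eqref{slow} again, the weight multiplying $D_t\theta_j$ in \eqref{Hdot} is positive and comparable to $L(1+r^2)$ on $\Omega$. Hence
\[
\dot{\mathcal H}_j\le-cL^2S_j+CL^2S_{j-1}+Cg^{-2}q,\qquad\dot\beta\le CL\sum_jS_j .
\]
For a sufficiently small $\gamma$ we obtain the monotonicity formula
\[
\dot{\mathcal L}+cL^2\sum_jS_j\le Cg^{-2}q .
\]
By \eqref{equiv}, \eqref{gint} and Gronwall's inequality,
\begin{equation}\label{sep}
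q(t)+L^2\int_{t_0}^t\sum_jS_j\,dt'\le Cq(t_0)
\end{equation}
throughout the interval, whatever its length.

\emph{Step 2. Passing intervals.} Here $g=1$. The functions $\varphi_j=\varphi((x-X_j)/4)$ have disjoint supports, and
\[
\theta_j=\varphi_j+\frac1N\Big(1-\sum_i\varphi_i\Big)
\]
satisfies \eqref{part}. We have $|\nabla\theta_j|\le C$ and $|D_t\theta_j|\le CL$, and both vanish outside $\Omega$. By \eqref{Hdot},
\[
|\dot{\mathcal L}|\le C(L^2\sigma+q)\le CLq .
\]
The interval has length at most $C/L$, so again $q(t)\le Cq(t_0)$.

\emph{Step 3. Conclusion.} There are at most $2N^2+1$ intervals. So \eqref{q0} gives
\begin{equation}\label{qfinal}
q(t)\le C\ep^2L\qquad\text{on }[0,t_*).
\end{equation}
Now integrate \eqref{Pj}, using \eqref{sep} on separated intervals and $\sigma\le C\ep^2$ on passing intervals. On each interval the variation of $P_j$ is at most $C\ep^2+C\int g^{-3}dt$. Since $\hat R_j=R_j+O(\ep^2)$, we find
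\begin{equation}\label{Rfinal}
|R_j(t)-r_j|\le C\ep^2+C\int_0^tg^{-3}\,dt'\le\frac CL .
\end{equation}
Let $i<j$ in the original numbering. By (H3), \eqref{Rfinal} and \eqref{gint}, either $|R_i-R_j|\ge1/M-C/L$, or $Z_i-Z_j\ge1/M-C\ep$.

All the inequalities in \eqref{boot} are thus strictly improved. If $t_*$ were finite, the centers would have limits at $t_*$, and Lemma \ref{motion} would continue them beyond $t_*$. Hence $t_*=\infty$.

Assertion (ii) follows from \eqref{dyson} and \eqref{qfinal}. Assertion (iii) follows from (ii) and \eqref{Rfinal}. The second bound in (i) is contained in the bounds on $T_j$, $\sigma$ and $b_*$. For the first, \eqref{qfinal} shows that $\xi_j$ is within $C\ep L^{1/2}$ of $\ep^{-2}w_j(y)$ in $L^1(\nu)$. For bounded $y$ we have $y=\sqrt{R_j}(x-X_j)/\ep+O(\ep)$. Comparing superlevel sets, we see that $\ep^{-2}w_j(y)$ is within $C\ep$ of $\Xi_j[X_j]$.
\end{proof}

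\begin{proof}[Proof of Corollary \ref{cor}]
It suffices to prove that $|R_j(t)-r_j|\le C\ep^2$. The other claims then follow from Theorem \ref{main}(ii) with \eqref{far}, and from Theorem \ref{main}(i) at the times $0$ and $t$.

In case (a), \eqref{gint} gives $g(t)\ge c(\ep^{-1}+Lt)$, and the bound follows from \eqref{Rfinal}.

In case (b), use \eqref{dirac}, \eqref{Eexp}, \eqref{Esplit} and \eqref{qfinal}. At both times $0$ and $t$,
\[
P(\xi)=\sum_{j=1}^2\frac{\kappa_jR_j^2}2+O(\ep^2),\qquad E(\xi)=\sum_{j=1}^2e_j(R_j)+O(\ep^2L),
\]
because $G(X_1,X_2)=O(\ep^3)$. Let $\delta_j$ be the change of $\kappa_jR_j^2/2$ between these times. The conservation laws, the mean value theorem and \eqref{Rfinal} give
\[
\delta_1+\delta_2=O(\ep^2),\qquad\big(v_1L+O(1)\big)\delta_1+\big(v_2L+O(1)\big)\delta_2=O(\ep^2L).
\]
Since $v_1-v_2\ge1/M$, both $\delta_1$ and $\delta_2$ are $O(\ep^2)$.
\end{proof}

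\end{document}
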